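\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,esint}

\newcommand{\e}{\mathfrak{e}}
\newcommand{\ab}{\mathfrak{a}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\spn}{\operatorname{span}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Uniform non-collapsing of K\"ahler-Einstein manifolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kazhdan-Margulis theorem for K\"ahler-Einstein manifolds of general type. Outside a set containing at most a fraction $\delta$ of the volume, the curvature and the injectivity radius are controlled in terms of $\delta$ and the dimension alone. No bound on the volume or the diameter is assumed. The volume estimate also holds for K\"ahler-Einstein currents on canonical models with crepant singularities. It follows from a Riemannian theorem, valid in every dimension: a negative Einstein manifold with bounded mean square curvature is non-collapsed on most of its volume. Applications include a compactness theorem for all canonically polarized manifolds of a given dimension, and uniform asymptotics for their Bergman kernels.
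\end{abstract}

\maketitle

{\footnotesize \tableofcontents}

\section{Introduction}

A compact K\"ahler manifold with ample canonical bundle carries a unique K\"ahler metric with $\Ric(g)=-g$, by the theorem of Aubin and Yau \cite{Au, Y}. A canonical model of general type carries a unique K\"ahler-Einstein current \cite{EGZ}. The link between the Riemannian and the algebraic geometry of these metrics is now well understood as long as they do not collapse. Donaldson and Sun \cite{DS} proved that non-collapsed polarized limits are projective varieties, and Dai and Liu \cite{DL} recently constructed the complex structure on general non-collapsed K\"ahler limits. Song \cite{S1} identified the metric completion of a K\"ahler-Einstein current with the underlying variety when the singularities are crepant. Guo, Song and Sturm \cite{GSS} have extended this to all klt singularities.

For a negative Einstein constant, non-collapsing is itself the main difficulty. The diameter is unbounded even when the volume is fixed, and it is not clear that a sequence of such manifolds contains any sequence of non-collapsed balls. Song conjectured \cite[Conjecture 5.2]{S1} that every sequence with volume at most $V$ has a pointed limit homeomorphic to a quasi-projective variety. This was proved by Song, Sturm and Wang \cite{SSW}, building on \cite{S2}. Their proof uses the compactness of the moduli space of semi-log canonical models \cite{HMX}, and it produces a unit ball whose volume is bounded below in terms of $n$ and $V$. The dependence on $V$ is inherent in that method, since a different moduli space is used for each volume.

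The locally symmetric case suggests that $V$ should play no role. By the theorem of Kazhdan and Margulis \cite{KM}, every finite volume quotient of a symmetric space of non-compact type has a point whose injectivity radius is bounded below in terms of the symmetric space only. Gelander \cite{Ge} showed that such points fill most of the volume. Our first theorem extends these statements to K\"ahler-Einstein metrics.

\begin{theorem}\label{main1}
For every $n\geq 1$ and $\delta\in(0,1)$ there exist $\kappa, r>0$, depending only on $n$ and $\delta$, with the following property. Let $X$ be an $n$-dimensional canonical model of general type which is smooth or has crepant singularities, and let $g$ be its K\"ahler-Einstein metric, with $\Ric(g)=-g$. Then the following hold.
\begin{enumerate}
\item The thin part of $X$ satisfies
$$\Vol\{x\in X ~|~ \Vol B(x,1)<\kappa\}\leq \delta \Vol(X).$$
In particular, $X$ contains a unit ball whose volume is at least a positive constant depending only on $n$.

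\medskip

\item If $X$ is smooth, then for every $x$ outside a set of volume at most $\delta\Vol(X)$, we have $|\Rm|\leq r^{-2}$ and $\operatorname{inj}\geq r$ on $B(x,r)$.
\end{enumerate}
\end{theorem}

An exceptional set is necessary, as the collars in hyperbolic surfaces show. For smooth surfaces, the existence of one non-collapsed ball with a universal constant follows from the work of Cheeger and Tian \cite{CT} on Einstein $4$-manifolds together with Noether's inequality. For $n\geq 3$ we know of no earlier estimate that is independent of the volume.

Algebraic geometry enters the proof of Theorem \ref{main1} only through an elementary Chern number inequality, which bounds the average of $|\Rm|^2$ in terms of $n$. The main work is in the following Riemannian theorem.

\begin{theorem}\label{main2}
For every $d\geq 2$, $\Lambda\geq 1$ and $\delta\in(0,1)$ there exists $\kappa=\kappa(d,\Lambda,\delta)>0$ with the following property. Let $(M,g)$ be a complete $d$-dimensional Riemannian manifold or orbifold of finite volume with
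$$\Ric(g)=-g, \qquad \int_M|\Rm|^2\leq \Lambda\Vol(M).$$
Then
$$\Vol\{x\in M~|~\Vol B(x,1)<\kappa\}\leq \delta\Vol(M).$$
\end{theorem}

Theorem \ref{main2} extends the non-collapsing theorem of Cheeger and Tian \cite{CT} from dimension $4$ to all dimensions. Their proof rests on an $\epsilon$-regularity theorem and on the Chern-Gauss-Bonnet formula, and it uses the scale invariance of $\int|\Rm|^2$. For $d>4$ the $L^2$ norm is below the critical exponent $d/2$, and it gives no pointwise control of the curvature. Our proof uses no $\epsilon$-regularity. Applied to locally symmetric orbifolds, Theorem \ref{main2} also recovers the lower bound of Kazhdan and Margulis for the covolume of lattices.

We give three applications. The first is a compactness theorem, in the sense of Benjamini and Schramm, for all canonically polarized manifolds of a given dimension. The base point is chosen at random, and in return the volume bound in Song's conjecture is no longer needed to obtain a complex analytic limit.

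\begin{corollary}\label{cor1}
Let $(X_j,g_j)$ be any sequence of compact $n$-dimensional K\"ahler-Einstein manifolds with $\Ric(g_j)=-g_j$, and let $x_j\in X_j$ be distributed according to the normalized volume. After passing to a subsequence, the laws of $(X_j,g_j,x_j)$ converge weakly for the pointed Gromov-Hausdorff topology. The limit is almost surely non-collapsed. Hence it is a normal complex space with klt singularities, and its metric is K\"ahler-Einstein outside a closed set of Hausdorff dimension at most $2n-4$.
\end{corollary}

The second says that no volume is lost in the limit.

\begin{corollary}\label{cor2}
Let $(M_j,g_j)$ be closed $d$-dimensional manifolds with
$$\Ric(g_j)=-g_j, \qquad \sup_j\int_{M_j}|\Rm|^2<\infty, \qquad \Vol(M_j)\rightarrow V>0.$$
After passing to a subsequence, there are at most countably many sequences of base points, at diverging distances from each other, whose pointed limits $M_\infty^a$ are non-collapsed and satisfy
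$$\sum_a \Vol(M_\infty^a)=V.$$
\end{corollary}

For $d=4$ this is due to Cheeger and Tian \cite{CT}. For K\"ahler-Einstein manifolds of bounded volume it is contained in \cite{SSW}, where the limits are moreover shown to be finite in number and quasi-projective. Corollary \ref{cor2} gives a differential geometric proof of the existence of these limits and of the conservation of volume, without the minimal model program.

The third application concerns the Bergman kernel $\rho_m=\sum_i|s_i|^2$, where $\{s_i\}$ is an orthonormal basis of $H^0(X,K_X^m)$ and all norms are induced by the K\"ahler-Einstein metric. Tian's asymptotic formula \cite{T} holds in the mean uniformly over all manifolds of a given dimension.

\begin{corollary}\label{cor3}
For each $n$,
$$\lim_{m\rightarrow\infty}\ \sup_X\ \frac{1}{\Vol(X)}\int_X\left|\left(\frac{2\pi}{m}\right)^n\rho_m-1\right|dV=0,$$
where $X$ ranges over all compact $n$-dimensional K\"ahler manifolds with ample canonical bundle.
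\end{corollary}

We now describe the proof of Theorem \ref{main2}. Where $M$ collapses, the exponential map of its frame bundle fails to be injective at a small scale. At the smallest such scale, we consider differences of vectors with the same image. They span a subspace of the space of $1$-jets of Killing fields. At most points this subspace is asymptotically commutative, and asymptotically parallel for Kostant's Killing transport \cite{Kos}. It therefore behaves like an abelian algebra of Killing fields. When the Ricci curvature is negative, the mean curvature of the orbits of such an algebra has positive divergence, and this is incompatible with a finite invariant measure.

Several of these ideas have a history. For collapse with bounded curvature, local Killing fields are provided by Cheeger, Fukaya and Gromov \cite{CFG}, and the use of the Bochner formula against them is due to Rong \cite{R}. The Laplacian of the volume of orbits is used in \cite{NT, BL}. That the shortest loops commute is the idea behind the theorems of Bieberbach and Gromov, see \cite{BK}. Estimates along most trajectories of a volume preserving flow appear in \cite{CD, KW}, and passing to a random limit is the method of \cite{Ge}. The new point is the construction of the Killing fields from integral bounds. It is based on an exact, almost measure preserving way of moving the two endpoints of a path, and it needs the curvature to be controlled only along the paths that are used.

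The proof is by contradiction, and our constants are not effective.

\section{Preliminaries}

Throughout the paper, $C$ denotes a constant depending only on the dimension unless we say otherwise. Orbifolds are assumed to be effective, so that their frame bundles are manifolds.

\subsection{The frame bundle}

Let $(M,g)$ be complete, of dimension $d$ and of finite volume, and let $\pi:P\rightarrow M$ be its orthonormal frame bundle. We set
$$\e=\mathbb{R}^d\oplus\mathfrak{so}(d),\qquad N=\dim\e,\qquad |(\xi,B)|^2=|\xi|^2+|B|^2,$$
where $|B|$ is the Hilbert-Schmidt norm. We identify $\xi\in\mathbb{R}^d$ with $(\xi,0)$. We fix an orthonormal basis of $\e$ and write $Q_s=(-s,s)^N\subset \e$. The Lebesgue measure of a set $E\subset\e$ is $|E|$.

For $Z=(\xi,B)\in\e$, let $X_Z$ be the sum of the standard horizontal vector field of $\xi$ and the fundamental vector field of $B$. These fields trivialize $TP$ and they are complete. We write $p\cdot Z$ for the time one flow of $X_Z$ starting from $p$.

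A frame $p$ turns the curvature into an algebraic curvature tensor $R(p)$ on $\mathbb{R}^d$, with the convention $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. The structure equations \cite[Chapter III]{KN} say that $[X_Z,X_W](p)=X_{c_p(Z,W)}(p)$, where $c_p=c_{R(p)}$ and
\begin{equation}\label{structure}
c_R\big((\xi,B),(\xi',B')\big)=\big(B\xi'-B'\xi,\ [B,B']-R(\xi,\xi')\big).
\end{equation}

Let $m$ be the measure on $P$ defined by the trivialization. Then $m(\pi^{-1}(A))$ is a dimensional constant times $\Vol(A)$. Since $c_p(Z,\cdot)$ has trace zero, every map $p\mapsto p\cdot Z$ preserves $m$. We write $\E$ for the average over $P$ with respect to $m$.

Let $|c|$ be the operator norm of the bilinear map $c$, and set
$$|Dc|=\sup_{|Z|=1}|X_Zc|,\qquad f=1+|c|^2+|Dc|.$$
Then
\begin{equation}\label{fbound}
f\leq C(1+|\Rm|^2+|\nabla \Rm|).
\end{equation}

\subsection{A gradient estimate}

The next lemma rests on the refined Kato inequality for Einstein metrics, which goes back to \cite{BKN}. We state it in a form that also applies to singular spaces.

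\begin{lemma}\label{kato}
Let $(M,g)$ be a possibly incomplete $d$-dimensional manifold or orbifold of finite volume, with $\Ric(g)=-g$ and $|\Rm|\in L^2$. Let $a=1/(2d)$. Suppose that there are compactly supported Lipschitz functions $0\leq\chi_j\leq1$ with $\chi_j\rightarrow1$ pointwise and $\int_M|\nabla\chi_j|^{4/(1+a)}\rightarrow0$. Then
$$\int_M|\nabla\Rm|\leq C\int_M|\Rm|^2.$$
Such functions $\chi_j$ exist if $M$ is complete.
\end{lemma}

\begin{proof}
Let $u=|\Rm|$. Since $\Ric=-g$, we have $u\geq C^{-1}$, and so $u$ is smooth. As a $2$-form with values in $\Lambda^2$, the tensor $\Rm$ is closed and coclosed. In an orthonormal frame with $e_1$ parallel to $\nabla u$, this gives
\begin{align*}
|\nabla u|^2\leq|\nabla_1\Rm|^2&=\Big|\sum_{j>1}e_j\wedge\nabla_j\Rm\Big|^2+\Big|\sum_{j>1}\iota_{e_j}\nabla_j\Rm\Big|^2\\
&\leq(d-1)\sum_{j>1}|\nabla_j\Rm|^2.
\end{align*}
Hence $|\nabla u|^2\leq(1-1/d)|\nabla\Rm|^2$. Since $|\Delta\Rm|\leq Cu^2$, we obtain
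$$\Delta u\geq\frac{|\nabla\Rm|^2}{d\,u}-Cu^2.$$
Fix $K>0$ and let $\psi=\min(1,(K/u)^a)$, so that $|\nabla\psi|\leq a\psi|\nabla u|/u$. Multiplying by $\chi_j^2\psi$ and integrating by parts, we get
$$\int_M\chi_j^2\psi\frac{|\nabla\Rm|^2}{u}\leq C\int_Mu^2+CK^a\int_M|\nabla\chi_j|^2u^{1-a}.$$
The last term tends to $0$ by H\"older's inequality. Letting $j\rightarrow\infty$ and then $K\rightarrow\infty$ gives $\int|\nabla\Rm|^2/u\leq C\int u^2$. The lemma follows from the Cauchy-Schwarz inequality and the bound $u\leq Cu^2$. If $M$ is complete, we can take $\chi_j$ with $|\nabla\chi_j|\leq1/j$.
\end{proof}

\section{Einstein manifolds with bounded mean square curvature}

By Lemma \ref{kato}, Theorem \ref{main2} is a special case of the following theorem, which does not require the Einstein equation.

\begin{theorem}\label{general}
The conclusion of Theorem \ref{main2} holds for every complete $d$-dimensional manifold or orbifold of finite volume satisfying
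\begin{equation}\label{hyp}
\Ric(g)\leq-g,\qquad\int_M\left(|\Rm|^2+|\nabla\Rm|\right)\leq\Lambda\Vol(M).
\end{equation}
\end{theorem}

We assume (\ref{hyp}) throughout this section. By (\ref{fbound}), $\E f\leq C\Lambda$. A \emph{dyadic number} is a number $2^{-l}$ with $l$ a nonnegative integer.

\subsection{Moving the endpoints of a path}

Consider a smooth family of paths $\gamma(t,\tau)=p(\tau)\cdot tY(\tau)$, $t\in[0,1]$, and write $\partial_\tau\gamma=X_{J}$ with $J(t,\tau)\in\e$. The structure equations give
\begin{equation}\label{jacobi}
\partial_tJ=\dot Y-c_\gamma(Y,J),
\end{equation}
where the dot denotes $d/d\tau$. For a small constant $\eta=\eta(d)>0$, let
$$k(p,Y)=\int_0^1|c|(p\cdot tY)\,dt,\qquad\Omega=\{(p,Y)\in P\times\e~|~|Y|\,k(p,Y)<\eta\}.$$
Apply (\ref{jacobi}) with $J(0)=0$. It shows that on $\Omega$ the differential of $Y\mapsto p\cdot Y$, read in the trivialization of $TP$, is $\operatorname{Id}+O(|Y|k)$. We choose $\eta$ so small that its Jacobian satisfies
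\begin{equation}\label{jac}
j(p,Y)=1+O(|Y|k)\in[1/2,2].
\end{equation}
Thus $(p,Y)\mapsto(p,p\cdot Y)$ is a local diffeomorphism from $\Omega$ to $P\times P$.

Given $U,W\in\e$ with $|U|,|W|\leq1$, we lift the vector field $(X_U,X_W)$ from $P\times P$ to $\Omega$. The trajectory $(p(\tau),Y(\tau))$ of the lift starting at $(p,Y)$ satisfies
\begin{equation}\label{exact}
p(\tau)=p\cdot\tau U,\qquad p(\tau)\cdot Y(\tau)=(p\cdot Y)\cdot\tau W.
\end{equation}
For fixed $p$ and $\tau$, the map $Y\mapsto Y(\tau)$ is a diffeomorphism between open subsets of $\e$. The flow of $X_W$ preserves $m$, so (\ref{exact}) gives
\begin{equation}\label{jacflow}
\det\frac{\partial Y(\tau)}{\partial Y}=\frac{j(p,Y)}{j(p(\tau),Y(\tau))}\in[1/4,4].
\end{equation}

Let $s$ be dyadic and $Y\in Q_s$. Let $\tau_*$ be the supremum of the times $\tau\leq1$ up to which the trajectory exists in $\Omega\cap(P\times Q_{4s})$. We set $\tau_*=0$ if $(p,Y)\notin\Omega$. Define
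\begin{align*}
I_{s,U,W}(p,Y)={}&f(p)+\int_0^1\big(f(p\cdot tU)+f(p\cdot tY)\big)\,dt\\
&+\int_0^{\tau_*}\!\!\int_0^1f\big(p(\tau)\cdot tY(\tau)\big)\,dt\,d\tau,\\
\D_{s,U,W}(p)={}&\{Y\in Q_s~|~I_{s,U,W}(p,Y)\leq s^{-1/4}\}.
\end{align*}
For $|V|\leq1$, let $A_V(p)\in GL(\e)$ be the value at $\tau=1$ of the solution of
$$\dot A=c_{p\cdot\tau V}(A\,\cdot\,,V),\qquad A(0)=\operatorname{Id}.$$
This is the Killing transport along the path $p\cdot\tau V$. We also set $K_V(p)=e^{k(p,V)}$, which bounds the norms of $A_V(p)$ and of its inverse.

\begin{lemma}\label{move}
There is a dyadic number $s_0=s_0(d)$ such that the following hold for dyadic $s\leq s_0$.
\begin{enumerate}
\item $\displaystyle\E\fint_{Q_s}I_{s,U,W}(p,Y)\,dY\leq C\Lambda$.

\smallskip

\item If $U,W\in Q_s$ and $Y\in\D_{s,U,W}(p)$, then $Y(1)=Y+W-U+O(s^{7/4})$. More precisely,
$$Y(1)=Y+W-U+\tfrac12c_p\left(Y+\tfrac12(W-U),\,U+W\right)+O(s^{5/2}).$$

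\item If $U=W=V$, $K=K_V(p)\leq s^{-1/4}$, $Y\in\D_{s,V,V}(p)$ and $|Y|\leq s/K$, then
$$Y(1)=A_V(p)Y+O(Ks^{7/4}).$$
\end{enumerate}
In (2) and (3), the trajectory exists in $\Omega$ for all $\tau\in[0,1]$, and the Jacobian of $Y\mapsto Y(1)$ at $Y$ is $1+O(s^{3/4})$.
\end{lemma}

\begin{proof}
The first three terms of $I$ have average $\E f$. For fixed $\tau$, the flow maps the subset $\{\tau<\tau_*\}$ of $P\times Q_s$ injectively into $P\times Q_{4s}$. By (\ref{jacflow}) it changes the measure $dm\,dY$ by a factor of at most $4$. So the last term has average at most $4^{N+1}\E f$, which proves (1).

Let $\ell=|U|+|W|$. Along a trajectory we have $J(0)=U$ and $J(1)=W$. Integrating (\ref{jacobi}) gives
\begin{equation}\label{ydot}
\dot Y=W-U+\int_0^1c_\gamma(Y,J)\,dt,
\end{equation}
and $|J(t)-(1-t)U-tW|\leq2|Y|k\sup|J|$. For $\eta\leq1/4$ it follows that
\begin{equation}\label{jlin}
\sup|J|\leq2\ell,\qquad J(t)=(1-t)U+tW+O(\ell|Y|k).
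\end{equation}

Now suppose that $I\leq s^{-1/4}$. Then $k(p,Y)\leq s^{-1/4}$, so $(p,Y)\in\Omega$ if $s_0$ is small. By (\ref{jlin}) we have $|\dot k|\leq C\int_0^1|Dc|(\gamma)\,dt$. Hence
$$k\leq Cs^{-1/4},\qquad|Y|k\leq Cs^{3/4}\qquad\text{for }\tau<\tau_*.$$
The trajectory therefore stays away from the boundary of $\Omega$, and it can stop before time $1$ only by reaching $\partial Q_{4s}$. The assertion about the Jacobian follows from (\ref{jac}) and (\ref{jacflow}).

Next we substitute (\ref{jlin}) in (\ref{ydot}). We use $k^2\leq\int_0^1|c|^2(\gamma)\,dt$ and $|c_{\gamma(t,\tau)}-c_{p(\tau)}|\leq|Y|\int_0^1|Dc|(\gamma)\,dt$. The result is
\begin{equation}\label{ode}
\dot Y=W-U+\tfrac12c_{p(\tau)}(Y,U+W)+b(\tau),\qquad\int_0^{\tau_*}|b|\,d\tau\leq C\ell s^{7/4}.
\end{equation}

In case (2) we have $\ell\leq Cs$, and (\ref{ydot}) gives $Y(\tau)=Y+\tau(W-U)+O(s^{7/4})$. So the trajectory does not reach $\partial Q_{4s}$. The bound on $I$ also gives $|c_p|\leq s^{-1/8}$ and $|c_{p(\tau)}-c_p|\leq Cs^{3/4}$. Inserting these three estimates in (\ref{ode}) and integrating proves (2).

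In case (3), Gronwall's inequality applied to (\ref{ode}) shows that $Y(\tau)$ differs from $A(\tau)Y$ by at most $CKs^{7/4}$. In particular $|Y(\tau)|\leq2s$, and (3) follows.
\end{proof}

We will need these estimates at a scale that depends on $p$. The errors are powers of $s$, so at most points we can impose them at all small scales simultaneously.

\begin{definition}
For $|V|\leq1$, let $\sigma_V(p)$ be the largest dyadic number $\sigma\leq s_0$ such that for every dyadic $s\leq\sigma$,
$$\fint_{Q_s}\left(\fint_{Q_s}I_{s,U,0}\,dU+\sum_{W\in\{\pm s/2\}^N}I_{s,0,W}+I_{s,V,V}+I_{s,-V,-V}\right)(p,Y)\,dY\leq s^{-1/8}.$$
We set $\sigma_V(p)=0$ if there is no such number. A vector $U\in Q_s$ is \emph{$s$-regular} at $p$ if $|Q_s\setminus\D_{s,U,0}(p)|\leq s^{1/16}|Q_s|$.
\end{definition}

By Lemma \ref{move}(1) and Markov's inequality, summed over dyadic $s\leq\sigma$, we have
\begin{equation}\label{sigma}
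m\{\sigma_V<\sigma\}\leq C\Lambda\sigma^{1/8}m(P)\qquad\text{for dyadic }\sigma\leq s_0.
\end{equation}
If $s\leq\sigma_V(p)$, Markov's inequality also gives the following.
\begin{itemize}
\item Each of the sets $\D_{s,\pm V,\pm V}(p)$ and $\D_{s,0,W}(p)$, for $W\in\{\pm s/2\}^N$, omits at most a fraction $s^{1/8}$ of $Q_s$.
\item The $s$-regular vectors omit at most a fraction $s^{1/16}$ of $Q_s$.
\end{itemize}

\subsection{The collapsing scale}

\begin{definition}
Two vectors $Y,Y'\in\e$ are \emph{partners} at $p$ if
$$Y\neq Y',\qquad(p,Y),(p,Y')\in\Omega,\qquad p\cdot Y=p\cdot Y'.$$
Let $q_p(s)$ be the fraction of $Q_s$ occupied by vectors that have a partner in $Q_s$. The \emph{collapsing scale} $\lambda(p)$ is the least dyadic number $s$ with $q_p(s)\geq s^{1/32}$. We set $\lambda(p)=\infty$ if there is none.
\end{definition}

The set of $(p,Y)$ for which $Y\in Q_s$ has a partner in $Q_s$ is open, so $\lambda$ is measurable. The map $Y\mapsto p\cdot Y$ is injective near $0$, so $\lambda(p)>0$. We decrease $s_0$ so that $s_0^{1/8}+s_0^{1/32}\leq1/2$ and $\sqrt Ns_0<1$.

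\begin{lemma}\label{volume}
Let $\sigma$ be dyadic with $\sigma\leq\sigma_V(p)$ and $\sigma<\lambda(p)$. Then $\Vol B(\pi(p),1)\geq C^{-1}\sigma^N$.
\end{lemma}

\begin{proof}
At least half of $Q_\sigma$ consists of vectors $Y$ that satisfy $(p,Y)\in\Omega$ and have no partner in $Q_\sigma$. On this set the map $Y\mapsto p\cdot Y$ is injective, with Jacobian at least $1/2$. Its image lies in $\pi^{-1}(B(\pi(p),1))$.
\end{proof}

By (\ref{sigma}) and Lemma \ref{volume}, Theorem \ref{general} reduces to the following proposition.

\begin{proposition}\label{scale}
For every $\delta>0$ there exists $\sigma=\sigma(d,\Lambda,\delta)>0$ such that $m\{\lambda\leq\sigma\}\leq\delta\,m(P)$.
\end{proposition}

\subsection{Periods}

Suppose that $\lambda=\lambda(p)\leq e^{-10}$, and let $s(p)$ be the least dyadic number that is at least $\lambda|\log\lambda|$. A \emph{period} at $p$ is a difference $Z'-Z$, where $Z,Z'\in Q_{s(p)/16}$ are $s(p)$-regular at $p$ and $p\cdot Z=p\cdot Z'$. We define
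$$S(p)=\text{the closure of }\{0\}\cup\{\alpha/\lambda(p)~|~\alpha\text{ is a period at }p\}.$$
If $\lambda(p)>e^{-10}$, we set $S(p)=\{0\}$.

Let $\mathcal K$ be the space of closed subsets of $\e$ containing $0$, with the Fell topology. It is compact and metrizable. Convergence $S_i\rightarrow S$ means that every point of $S$ is a limit of points of $S_i$, and that every subsequential limit of such points lies in $S$. The linear span is a Borel function on $\mathcal K$. For open $O\subset\e$, the set $\{p~|~S(p)\cap O\neq\emptyset\}$ is the projection of a Borel set. Hence $p\mapsto S(p)$ is measurable for the completion of $m$.

In this subsection we fix $V$ with $|V|\leq1$. We consider a sequence of spaces $M_i$ satisfying (\ref{hyp}), and frames $p_i\in P_i$ such that
\begin{equation}\label{seq}
\lambda(p_i)\rightarrow0,\qquad\inf_i\sigma_V(p_i)>0,\qquad R(p_i)\rightarrow R,\qquad S(p_i)\rightarrow S.
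\end{equation}
We suppress the index and write $p$, $\lambda=\lambda(p)$ and $s=s(p)$. Implied constants may now depend on the sequence. Note that $\lambda=o(s)$, and that $s^a=o(\lambda^{a'})$ whenever $a>a'>0$.

A sequence of sets $E\subset\e$ is \emph{negligible} if $|E\cap Q_{t\lambda}|=o(\lambda^N)$ for every fixed $t$. For example, the vectors that are not $s$-regular form a negligible set. A sequence of maps $T$ is a \emph{near translation} by $\bar\alpha\in\e$ if it has the following properties.
\begin{itemize}
\item $T$ is defined on the complement of a negligible set, and it is the restriction of a diffeomorphism between open sets.
\item On its domain, the Jacobian of $T$ is $1+o(1)$ and $T(Y)=Y+\lambda\bar\alpha+o(\lambda)$.
\end{itemize}
Images and preimages of negligible sets under near translations are negligible. So a composition of two near translations is again one.

Finally, the minimality of $\lambda$ gives
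\begin{equation}\label{minimal}
q_p(\lambda/2)<(\lambda/2)^{1/32}\rightarrow0.
\end{equation}

The first lemma shows that a single period acts on almost all vectors, in the manner of a deck transformation.

\begin{lemma}\label{deck}
Let $\alpha$ be periods with $\alpha/\lambda\rightarrow\bar\alpha$. Then there is a near translation $T_\alpha$ by $\bar\alpha$ such that, on its domain, $(p,Y)$ and $(p,T_\alpha Y)$ lie in $\Omega$, and
\begin{equation}\label{deckformula}
p\cdot T_\alpha Y=p\cdot Y,\qquad T_\alpha Y=Y+\tilde\alpha+\tfrac12c_p(\alpha,Y)+O(s^{5/2}).
\end{equation}
Here $\tilde\alpha=\alpha+O(s^2)$ does not depend on $Y$.
\end{lemma}

\begin{proof}
Write $\alpha=Z'-Z$ as in the definition of a period. Let $L_Z$ be the map $Y\mapsto Y(1)$ on $\D_{s,Z,0}(p)$, for $(U,W)=(Z,0)$. By (\ref{exact}) and Lemma \ref{move}(2),
$$(p\cdot Z)\cdot L_ZY=p\cdot Y,\qquad L_ZY=Y-Z+\tfrac12c_p(Y,Z)+O(s^{5/2}).$$
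The same holds for $Z'$.

The map $L_{Z'}$ is injective with Jacobian $1+O(s^{3/4})$. Its domain omits at most a fraction $s^{1/16}$ of $Q_s$, and its image lies within distance $O(s^2)$ of $Q_s-Z'$. Comparing volumes, we see that the image contains $Q_s-Z'$ up to a set of measure $O(s^{N+1/16})$. Since $L_Z$ maps the points of its domain in $Q_{s/16}$ into $Q_s-Z'$, the map
$$T_\alpha=L_{Z'}^{-1}\circ L_Z$$
is defined on $Q_{s/16}$ outside a set of measure $O(s^{N+1/16})=o(\lambda^N)$.

Because $p\cdot Z=p\cdot Z'$, we have $p\cdot T_\alpha Y=p\cdot Y$. The vector $Y'=T_\alpha Y$ satisfies
$$Y'-Z'+\tfrac12c_p(Y',Z')=Y-Z+\tfrac12c_p(Y,Z)+O(s^{5/2}).$$
As $c_p$ is bounded, this gives first $Y'=Y+\alpha+O(s^2)$. Substituting back gives (\ref{deckformula}) with $\tilde\alpha=\alpha-\frac12c_p(\alpha,Z')$.
\end{proof}

\begin{lemma}\label{nonzero}
$S\neq\{0\}$.
\end{lemma}

\begin{proof}
The proof has three steps.
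\begin{enumerate}
\item Let $E\subset Q_\lambda$ be the set of vectors that are not $s$-regular, or that lie outside $\D_{\lambda,0,W}(p)$ for some $W\in\{\pm\lambda/2\}^N$. Then $|E|=o(\lambda^{1/32})|Q_\lambda|$.

Consider the vectors $Z\in Q_\lambda\setminus E$ that have partners in $Q_\lambda$, all of which lie in $E$. The map $Z\mapsto p\cdot Z$ is injective on this set. Its image is contained in the image of $\{Y\in E~|~(p,Y)\in\Omega\}$. By (\ref{jac}), the set has measure at most $4|E|$.

Let $F$ be the set of $Z\in Q_\lambda\setminus E$ that have a partner in $Q_\lambda\setminus E$. Since $q_p(\lambda)\geq\lambda^{1/32}$, we conclude that
\begin{equation}\label{Fbig}
|F|\geq(1-o(1))\lambda^{1/32}|Q_\lambda|.
\end{equation}

\medskip

\item We claim that for large $i$ there are partners $Z,Z'\in F$ with $|Z'-Z|>\lambda^{3/2}$. Suppose that, along a subsequence, there are none. Up to a null set, $Q_\lambda$ is the disjoint union of the cubes $Q_{\lambda/2}-W$ with $W\in\{\pm\lambda/2\}^N$. Remove from $F$ the points within distance $2\lambda^{3/2}$ of the boundaries of these cubes. They form a fraction $O(\lambda^{1/2})$ of $Q_\lambda$.

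Let $Z\in Q_{\lambda/2}-W$ be a remaining point, and let $Z'\in F$ be a partner of $Z$. Apply the map $Y\mapsto Y(1)$ associated with $(0,W)$ to both. By Lemma \ref{move}(2) at the scale $\lambda$, both images lie in $Q_{\lambda/2}$. They are distinct because the map is injective. By (\ref{exact}) they are partners at $p$. The Jacobian is $1+O(\lambda^{3/4})$, so summing over $W$ gives
$$|F|\leq\left((1+o(1))\,q_p(\lambda/2)+O(\lambda^{1/2})\right)|Q_\lambda|.$$
By (\ref{minimal}), this contradicts (\ref{Fbig}).

\medskip

\item The difference $\alpha=Z'-Z$ found in step (2) is a period with $\lambda^{3/2}<|\alpha|\leq C\lambda$. Along a subsequence, $\alpha/\lambda\rightarrow\bar\alpha\in S$. Suppose that $\bar\alpha=0$. We have $T_\alpha Y=Y+\alpha+O(s^2)\neq Y$, since $s^2=o(\lambda^{3/2})$. So every $Y\in Q_{\lambda/4}$ outside a negligible set has the partner $T_\alpha Y$ in $Q_{\lambda/2}$. This contradicts (\ref{minimal}). Hence $\bar\alpha\neq0$. \qedhere
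\end{enumerate}
\end{proof}

\begin{lemma}\label{commute}
$c_R(\bar\alpha,\bar\beta)=0$ for all $\bar\alpha,\bar\beta\in S$.
\end{lemma}

\begin{proof}
We may assume that $\bar\alpha$ and $\bar\beta$ are nonzero. Choose periods with $\alpha/\lambda\rightarrow\bar\alpha$ and $\beta/\lambda\rightarrow\bar\beta$. Both $T_\alpha T_\beta$ and $T_\beta T_\alpha$ are near translations by $\bar\alpha+\bar\beta$, and both preserve $p\cdot Y$. By (\ref{deckformula}),
$$T_\alpha T_\beta Y-T_\beta T_\alpha Y=c_p(\alpha,\beta)+O(s^{5/2})=\lambda^2\big(c_R(\bar\alpha,\bar\beta)+o(1)\big).$$
Suppose that $c_R(\bar\alpha,\bar\beta)\neq0$. Then for every $Y\in Q_{\lambda/4}-\lambda(\bar\alpha+\bar\beta)$ outside a negligible set, $T_\alpha T_\beta Y$ and $T_\beta T_\alpha Y$ are partners in $Q_{\lambda/2}$. Hence $q_p(\lambda/2)\geq2^{-N}-o(1)$, which contradicts (\ref{minimal}).
\end{proof}

\begin{lemma}\label{parallel}
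Let $p_i'=p_i\cdot V$. In addition to (\ref{seq}), suppose that $\inf_i\sigma_V(p_i')>0$, that $K_V(p_i)$ is bounded, and that
$$A_V(p_i)\rightarrow A,\qquad R(p_i')\rightarrow R',\qquad S(p_i')\rightarrow S'.$$
Then $\lambda(p_i')\rightarrow0$ and $A(\spn S)=\spn S'$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the map $Y\mapsto Y(1)$ of Lemma \ref{move}(3) at the scale $s$. It is defined outside a negligible set, it is injective, and its Jacobian is $1+o(1)$. It satisfies $p'\cdot\Phi(Y)=(p\cdot Y)\cdot V$. For each fixed $t$, it also satisfies $\Phi(Y)=AY+o(\lambda)$ on $Q_{t\lambda}$.

Take $\bar\alpha\in S\setminus\{0\}$, which exists by Lemma \ref{nonzero}, and periods with $\alpha/\lambda\rightarrow\bar\alpha$. For $Y\in Q_\lambda$ outside a negligible set, the vectors $\Phi(Y)$ and $\Phi(T_\alpha Y)$ are partners at $p'$, and
\begin{equation}\label{newperiod}
\Phi(T_\alpha Y)-\Phi(Y)=\lambda A\bar\alpha+o(\lambda).
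\end{equation}
They lie in $Q_{t\lambda}$ for some power $t$ of $2$ that is independent of $i$. Thus $q_{p'}(t\lambda)\geq t^{-N}-o(1)$. Writing $\lambda'=\lambda(p')$, we get $\lambda'\leq t\lambda$ for large $i$.

In particular, $p'$ also satisfies (\ref{seq}). The roles of $p$ and $p'$ can now be exchanged, because
$$\sigma_{-V}=\sigma_V,\qquad K_{-V}(p')=K_V(p),\qquad A_{-V}(p')=A_V(p)^{-1}.$$
So $\lambda/\lambda'$ is bounded as well. Along a subsequence it converges to some $\theta\in(0,\infty)$.

It follows that the vectors that are not $s(p')$-regular at $p'$ form a negligible set. We can therefore choose $Y$ so that both vectors on the left of (\ref{newperiod}) are $s(p')$-regular at $p'$. Their difference is then a period at $p'$, and so $\theta A\bar\alpha\in S'$. This proves that $A(\spn S)\subset\spn S'$. The reverse inclusion follows by symmetry.
\end{proof}

\subsection{A Bochner formula}

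This subsection is linear algebra. For $\epsilon\in(0,1]$, equip $\e$ with the inner product
$$\langle(\xi,B),(\xi',B')\rangle_\epsilon=\langle\xi,\xi'\rangle+\epsilon^2\langle B,B'\rangle.$$
For a nonzero subspace $\ab\subset\e$ with orthonormal basis $Z_a=(\xi_a,B_a)$, define
$$H_\epsilon(\ab)=-\sum_aB_a\xi_a\in\mathbb{R}^d.$$
This does not depend on the basis, and it is a smooth function on each Grassmannian of $\e$. If $\ab$ consists of the $1$-jets of commuting Killing fields, then $H_\epsilon(\ab)$ is a regularization of the gradient of the logarithm of the volume of their orbits.

Let $R$ be an algebraic curvature tensor, and let $e_1,\dots,e_d$ be the standard basis of $\mathbb{R}^d$. Define $D_j=D_j(R)\in\operatorname{End}(\e)$ by
$$D_j(\xi,B)=c_R((\xi,B),e_j)=(Be_j,\,R(e_j,\xi)),$$
and set
$$\operatorname{div}_\epsilon(\ab,R)=\sum_{j=1}^d\frac{d}{d\tau}\Big|_{\tau=0}\big\langle H_\epsilon\big((\operatorname{Id}+\tau D_j)\ab\big),e_j\big\rangle.$$

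\begin{lemma}\label{bochner}
Suppose that $\ab\neq0$, that $c_R(\ab,\ab)=0$, and that the Ricci tensor of $R$ is at most $-1$. Then
$$\operatorname{div}_\epsilon(\ab,R)\geq-C|R|\quad\text{for all }\epsilon\in(0,1],\qquad\liminf_{\epsilon\rightarrow0}\operatorname{div}_\epsilon(\ab,R)\geq1.$$
\end{lemma}

\begin{proof}
Let $v_{ab}=B_a\xi_b$. By (\ref{structure}), $v_{ab}=v_{ba}$. For an arbitrary basis with Gram matrix $G$, we have $H_\epsilon=-\sum G^{ab}B_a\xi_b$. At an orthonormal basis, the derivative of $G_{ab}$ in the direction $D_j$ is
$$\langle B_ae_j,\xi_b\rangle+\langle\xi_a,B_be_j\rangle+\epsilon^2\langle R(e_j,\xi_a),B_b\rangle+\epsilon^2\langle B_a,R(e_j,\xi_b)\rangle.$$
Differentiating the three factors of $H_\epsilon$ and summing over $j$, we obtain
\begin{equation}\label{div}
\begin{split}
\operatorname{div}_\epsilon(\ab,R)={}&-\sum_a\Ric(\xi_a,\xi_a)+\sum_a\Big(|B_a|^2-2\sum_b|v_{ab}|^2\Big)\\
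&+2\epsilon^2\sum_{a,b}\langle R(v_{ab},\xi_a),B_b\rangle.
\end{split}
\end{equation}

Fix a basis of $\ab$ that is orthogonal for both quadratic forms $|\xi|^2$ and $|B|^2$, and obtain $Z_a$ by normalizing it. Then the $\xi_a$ are mutually orthogonal and $|\xi_a|\leq1$.

The number $\langle B_a\xi_b,\xi_c\rangle$ is symmetric in $a,b$ and skew in $b,c$, so it vanishes. Hence the skew matrix $B_a$ maps the span of the $\xi_b$ into its orthogonal complement. This gives $|B_a|^2\geq2\sum_b|v_{ab}|^2$, so the second sum in (\ref{div}) is nonnegative.

The last sum in (\ref{div}) is bounded in absolute value by $C|R|\left(\sum_a\epsilon|B_a||\xi_a|\right)^2$. Each product $\epsilon|B_a||\xi_a|$ is at most $1/2$ and tends to $0$ with $\epsilon$. This proves the first assertion.

If some $\xi_a$ is nonzero, then $|\xi_a|\rightarrow1$ as $\epsilon\rightarrow0$, and the first sum in (\ref{div}) gives the second assertion. If all $\xi_a$ vanish, then $\operatorname{div}_\epsilon=\epsilon^{-2}\dim\ab\geq1$.
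\end{proof}

\subsection{Proof of Theorem \ref{main2}}

It remains to prove Proposition \ref{scale}. Suppose that it fails. Then there are $\delta>0$, spaces $M_i$ satisfying (\ref{hyp}), and numbers $\sigma_i\rightarrow0$ with $m\{\lambda\leq\sigma_i\}>\delta\,m(P_i)$. We derive a contradiction in four steps.

\begin{enumerate}
\item Let $p\in P_i$ be distributed according to the normalized measure $m$, and consider
$$\Xi(p)=(\lambda(p),S(p),R(p)).$$
The first two components take values in the compact spaces $[0,\infty]$ and $\mathcal K$, and $\E|R|^2\leq C\Lambda$. So after passing to a subsequence, the laws of $\Xi$ converge weakly to a probability measure $\mu$. We have
$$\mu\{\lambda=0\}\geq\delta,\qquad\int|R|^2d\mu\leq C\Lambda,$$
and the Ricci tensor of $R$ is at most $-1$ almost surely. We write $\ab=\spn S$.

\medskip

\item Fix $j\in\{1,\dots,d\}$ and $\tau\in(0,1]$, and let $V=\tau e_j$. Consider the joint law of
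$$\Xi(p),\quad\Xi(p\cdot V),\quad\sigma_V(p),\quad\sigma_V(p\cdot V),\quad K_V(p),\quad A_V(p).$$
These laws are tight, since $\E\log K_V\leq C\Lambda$. Let $\hat\mu$ be a subsequential limit, with coordinates $(\Xi,\Xi',\sigma,\sigma',K,A)$. The map $p\mapsto p\cdot V$ preserves $m$, so both $\Xi$ and $\Xi'$ have law $\mu$. By (\ref{sigma}), $\sigma$ and $\sigma'$ are positive almost surely.

Every point in the support of $\hat\mu$ is the limit of the values of these random variables at some sequence of frames $p_i$. If $\lambda=0$ and $\sigma,\sigma'>0$ at that point, then Lemmas \ref{nonzero}, \ref{commute} and \ref{parallel} apply to the sequence. Therefore, $\hat\mu$-almost surely on $\{\lambda=0\}$,
\begin{equation}\label{limit}
\ab\neq0,\qquad c_R(\ab,\ab)=0,\qquad\lambda'=0,\qquad\ab'=A\ab.
\end{equation}
The events $\{\lambda=0\}$ and $\{\lambda'=0\}$ have the same probability, so they agree up to a null set. Hence, for $h(\ab)=\langle H_\epsilon(\ab),e_j\rangle$,
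\begin{equation}\label{stationary}
\int_{\{\lambda=0\}}\big(h(A\ab)-h(\ab)\big)\,d\hat\mu=0.
\end{equation}

\medskip

\item We now differentiate (\ref{stationary}) in $\tau$. Let $b=\tau k(p,V)$. The differential equation for $A_V(p)$ gives
$$\big|A_V(p)-\operatorname{Id}-\tau D_j(R(p))\big|\leq(e^b-1-b)+\tau^2\int_0^1|Dc|(p\cdot tV)\,dt.$$
We have $\min(1,e^b-1-b)\leq b^2$ and $\E b^2\leq\tau^2\E f$. Passing to the limit, we obtain
\begin{equation}\label{Aexp}
\int\min\big(1,|A-\operatorname{Id}-\tau D_j(R)|\big)\,d\hat\mu\leq C\Lambda\tau^2.
\end{equation}
Let $h'(\ab,R)$ be the derivative of $t\mapsto h((\operatorname{Id}+tD_j(R))\ab)$ at $t=0$. The function $h$ is smooth on a compact manifold. So for every invertible $A$,
$$|h(A\ab)-h(\ab)-\tau h'(\ab,R)|\leq C_\epsilon\Big(\min\big(1,|A-\operatorname{Id}-\tau D_j|\big)+\tau^2|D_j|^2\Big).$$
Indeed, this is Taylor's formula when $\tau|D_j|$ and $|A-\operatorname{Id}-\tau D_j|$ are both at most $1/4$. Otherwise it follows from the bounds $|h|\leq C_\epsilon$ and $|h'|\leq C_\epsilon|D_j|$. Together with (\ref{stationary}) and (\ref{Aexp}), it gives
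$$\Big|\int_{\{\lambda=0\}}h'(\ab,R)\,d\mu\Big|\leq C_\epsilon\Lambda\tau.$$
The left side does not depend on $\tau$, so it vanishes. Summing over $j$, we get
\begin{equation}\label{divzero}
\int_{\{\lambda=0\}}\operatorname{div}_\epsilon(\ab,R)\,d\mu=0\qquad\text{for every }\epsilon\in(0,1].
\end{equation}

\medskip

\item By (\ref{limit}), Lemma \ref{bochner} applies $\mu$-almost everywhere on $\{\lambda=0\}$. Since $|R|$ is integrable, Fatou's lemma and (\ref{divzero}) give
$$0=\liminf_{\epsilon\rightarrow0}\int_{\{\lambda=0\}}\operatorname{div}_\epsilon(\ab,R)\,d\mu\geq\mu\{\lambda=0\}\geq\delta.$$
\end{enumerate}

This contradiction proves Proposition \ref{scale}, and with it Theorems \ref{general} and \ref{main2}. \qed

\section{Canonical models of general type}

Let $X$ be an $n$-dimensional canonical model of general type with crepant singularities. This means that $K_X$ is ample and that there is a projective resolution $X'\rightarrow X$ for which $K_{X'}$ is the pullback of $K_X$. We allow $X'=X$. Let $g$ be the K\"ahler-Einstein metric on $X_{reg}$. Its K\"ahler current lies in $2\pi c_1(K_X)$, and $\Vol(X)=(2\pi)^nK_X^n/n!$.

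\subsection{An $L^2$-estimate for the curvature}

The following lemma combines known arguments. Linear bounds for Chern numbers in terms of the volume are proved in \cite{DuS}, and the use of the K\"ahler-Ricci flow follows \cite{Zy}.

\begin{lemma}\label{l2}
There exists $\Lambda=\Lambda(n)$ such that $\int_{X_{reg}}|\Rm|^2\leq\Lambda\Vol(X)$.
\end{lemma}

\begin{proof}
The case $n=1$ is trivial, so let $n\geq2$ and write $K=K_{X'}$.

Since $K$ is nef and big, Koll\'ar's effective base point free theorem \cite{Ko} gives $l=l(n)$ such that $|lK|$ is free. Let $S\subset X'$ be the intersection of $n-2$ general members. It is a smooth connected surface, and $K_S=(1+(n-2)l)K|_S$ is nef and big. Noether's inequality \cite[Chapter VII]{BHPV} gives $c_2(S)\leq5K_S^2+36\leq41K_S^2$. The total Chern classes are related by $c(X')|_S=c(S)(1+lK)^{n-2}$. Hence
\begin{equation}\label{chern}
c_2(X')\cdot K^{n-2}\leq CK^n.
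\end{equation}

For any K\"ahler metric $\omega$ on $X'$, with scalar curvature $\operatorname{scal}$, the Chern-Weil formulas for $c_1^2$ and $c_2$ give
\begin{equation}\label{apte}
\int_{X'}|\Rm|^2=a_1\int_{X'}\operatorname{scal}^2+\big(a_2c_2(X')-a_3K^2\big)\cdot[\omega]^{n-2},
\end{equation}
where $a_1,a_2,a_3>0$ depend only on $n$. If $X$ is smooth, we apply this to $g$ and the lemma follows.

In general, we apply (\ref{apte}) along a solution $\omega(t)$ of the normalized K\"ahler-Ricci flow on $X'$. As $t\rightarrow\infty$, we have $[\omega(t)]\rightarrow2\pi c_1(K)$, and $\omega(t)$ converges to $g$ locally smoothly over $X_{reg}$ \cite{Ts, TZ}. The scalar curvature is bounded uniformly in $t$ \cite{Z}, and the total volume converges to $\Vol(X_{reg},g)$. Therefore $\int\operatorname{scal}^2$ converges to $(2n)^2\Vol(X)$. The lemma now follows from (\ref{chern}), (\ref{apte}) and Fatou's lemma.
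\end{proof}

\subsection{The singular set}\label{singular}

Let $M=X_{reg}$, let $\hat X$ be its metric completion, and let $\Sigma=\hat X\setminus M$. We use the following facts from \cite[Theorem 1.2]{S1} and its proof. The space $\hat X$ is compact and homeomorphic to $X$. It is a non-collapsed limit of manifolds with $\Ric\geq-g$, so $\Vol B(x,r)\leq Cr^{2n}$ for $r\leq1$. The set $\Sigma$ is closed and has Hausdorff dimension at most $2n-4$.

Consequently, for every $q<4$ we can cover $\Sigma$ by finitely many balls $B(x_a,r_a)$, centered on $\Sigma$, in such a way that
\begin{equation}\label{cover}
\max_ar_a\quad\text{and}\quad\sum_ar_a^{-q}\Vol B(x_a,2r_a)\quad\text{are arbitrarily small.}
\end{equation}

\begin{proposition}\label{incomplete}
Theorem \ref{main2} holds for the incomplete manifolds $M=X_{reg}$.
\end{proposition}

\begin{proof}
For each $a$, take a cut-off function that vanishes on $B(x_a,r_a)$, equals $1$ outside $B(x_a,2r_a)$, and has gradient at most $1/r_a$. By (\ref{cover}), the minima of these functions satisfy the hypothesis of Lemma \ref{kato}. So (\ref{hyp}) holds, with $\Lambda$ replaced by $C\Lambda$.

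Section 3 uses completeness only to ensure that paths and trajectories do not leave $P$. We now include in the definition of $\Omega$ the requirement that $p\cdot tY$ be defined for $t\in[0,1]$. The set $\Omega$ is still open, and the flows of the $X_Z$ preserve $m$ wherever they are defined.

Fix $s$, $U$ and $W$. We claim that the following hold for almost every $(p,Y)\in P\times Q_s$.
\begin{enumerate}
\item The paths $p\cdot tU$ and $p\cdot tY$ are defined for all $t\in[0,1]$.
\item The projection to $M$ of the surface $\gamma(t,\tau)=p(\tau)\cdot tY(\tau)$, for $t\in[0,1]$ and $\tau<\tau_*$, does not accumulate on $\Sigma$.
\end{enumerate}

To prove (2), fix $\tau_0>0$. Take a covering as in (\ref{cover}) with $q=2$ and $r_a\leq\tau_0$, and let $w=\sum_ar_a^{-2}\mathbf 1_{B(x_a,2r_a)}$. By (\ref{jlin}), the map $\pi\circ\gamma$ is $C$-Lipschitz. Suppose that $\tau_*\geq\tau_0$ and that the surface accumulates on $\Sigma$. Then it enters some ball $B(x_a,r_a)$. So a set of parameters $(t,\tau)$ of area at least $C^{-1}r_a^2$ is mapped into $B(x_a,2r_a)$, and
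$$\int_0^{\tau_*}\!\!\int_0^1w(\pi\circ\gamma)\,dt\,d\tau\geq C^{-1}.$$
By the change of variables in the proof of Lemma \ref{move}(1), the integral of the left side over $P\times Q_s$ is at most $C|Q_s|\int_Mw$. This is arbitrarily small by (\ref{cover}). Since $\tau_0$ is arbitrary, (2) follows. The proof of (1) is the same, with one parameter and $q=1$.

We set $I_{s,U,W}=\infty$ on the null set where (1) or (2) fails. Then Lemma \ref{move} holds as stated. For each $V$, the map $p\mapsto p\cdot V$ is defined almost everywhere and preserves $m$. The rest of Section 3 uses only these facts, and so it applies without change.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

Part (1) follows from Lemma \ref{l2} and Proposition \ref{incomplete}. If $X$ is smooth, Theorem \ref{main2} applies directly.

For part (2), let $\varrho(x)$ be the supremum of the radii $r\leq1$ such that $|\Rm|\leq r^{-2}$ and $\operatorname{inj}\geq r$ on $B(x,r)$. We claim that for all $\kappa,\delta'>0$ there exists $r=r(n,\kappa,\delta')>0$ such that
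\begin{equation}\label{regular}
\Vol\big(B(x,1)\cap\{\varrho\leq r\}\big)\leq\delta'\Vol B(x,1)\qquad\text{whenever }\Vol B(x,1)\geq\kappa.
\end{equation}
Otherwise there is a sequence of counterexamples with $r\rightarrow0$, and it has a non-collapsed pointed limit. By Cheeger and Colding \cite[Theorems 7.2 and 7.3]{CC}, the regular set of the limit is open and has full measure, and the convergence is smooth on it. The volumes of the unit balls converge \cite{Co, CC}. So $\varrho$ is bounded below along the sequence on all but an arbitrarily small part of $B(x,1)$, which is a contradiction.

Let $\kappa$ be given by part (1) for $\delta/2$, and let $T=\{x~|~\Vol B(x,1)\geq\kappa\}$. The unit balls centered at a maximal $1$-separated subset of $T$ cover $T$. By volume comparison, the multiplicity of this covering is at most $C$. Summing (\ref{regular}) over these balls gives
$$\Vol\{\varrho\leq r\}\leq(\delta/2+C\delta')\Vol(X).$$
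Taking $\delta'=\delta/(2C)$ proves part (2). \qed

\subsection{Applications}

\noindent{\it Proof of Corollary \ref{cor1}.}
By Gromov's theorem, the pointed $2n$-manifolds with $\Ric\geq-g$ have compact closure in the pointed Gromov-Hausdorff topology. So a subsequence of the laws converges. Fix $\delta$, and let $\kappa$ be given by Theorem \ref{main1}. Let $\mathcal F$ be the closure of the set of pointed K\"ahler-Einstein manifolds with $\Ric=-g$ and $\Vol B(x,1)\geq\kappa$. Each of the laws gives $\mathcal F$ mass at least $1-\delta$. Since $\mathcal F$ is closed, so does the limit. As $\delta$ is arbitrary, the limit is almost surely a non-collapsed limit of K\"ahler-Einstein manifolds. Such a space is a normal complex space with klt singularities by \cite{DL}. Its singular set is closed and has real codimension at least $4$ by \cite{CC, CCT}. \qed

\medskip

\noindent{\it Proof of Corollary \ref{cor2}.}
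Since $V>0$, the averages of $|\Rm|^2$ are uniformly bounded. Let $\kappa_l$ be given by Theorem \ref{main2} for $\delta=1/l$. The set $\{x\in M_j~|~\Vol B(x,1)\geq\kappa_l\}$ contains at most $\Vol(M_j)/\kappa_l$ centers of disjoint unit balls. So it is covered by a number of balls of radius $2$ that is bounded independently of $j$.

Taking the centers for all $l$, we obtain countably many sequences of base points. After a diagonal argument, each sequence has a non-collapsed pointed limit, and the distance between any two sequences either stays bounded or tends to infinity. We keep one sequence from each class of sequences at bounded distance. Balls of fixed radius around the chosen sequences are eventually disjoint, and their volumes converge \cite{Co, CC}. Hence $\sum_a\Vol(M_\infty^a)\leq V$. For each $l$, finitely many such balls contain at least a fraction $1-1/l$ of the volume of $M_j$. This gives the reverse inequality. \qed

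\medskip

\noindent{\it Proof of Corollary \ref{cor3}.}
Let $u_m=(2\pi/m)^n\rho_m$. We first bound the average of $u_m$ from above. By Angehrn and Siu \cite{AS}, there exists $l=l(n)$ such that $|l'K_X|$ is free for all $l'\geq l$. Let $H=lK_X$. Restricting successively to general members of $|H|$ gives $h^0(X,kH)\leq\binom{k+n}{n}H^n$ for all $k\geq0$. Choose $k$ with $l\leq kl-m<2l$. Then $kH-mK_X$ is effective, and so
$$h^0(X,mK_X)\leq\left(1+\frac Cm\right)\frac{m^nK_X^n}{n!}.$$
This says that the average of $u_m$ over $X$ is at most $1+C/m$.

Now fix $\delta$, and let $r$ be given by Theorem \ref{main1}(2). Tian's construction of a peak section at $x$ \cite{T} uses two ingredients. One is the geometry of a fixed ball around $x$. The other is H\"ormander's estimate for $K_X^m$, whose constant depends only on $m$ because $\Ric=-g$. If $\varrho(x)\geq r$, elliptic regularity bounds all derivatives of the curvature on $B(x,r/2)$. The construction then gives $u_m(x)\geq1-\delta$ for all $m\geq m_0(n,r,\delta)$.

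For such $m$, the average of $\max(1-u_m,0)$ is at most $2\delta$. Since $|u_m-1|=u_m-1+2\max(1-u_m,0)$, the average of $|u_m-1|$ is at most $4\delta+C/m$. \qed

\subsection{Generalizations and conjectures}

The argument of Section \ref{singular} uses only an upper bound for the volume of balls and the dimension of the singular set. By \cite{GSS}, both are available for every projective variety with klt singularities and ample canonical divisor. To extend Theorem \ref{main1}(1) to all such varieties, it would therefore suffice to extend Lemma \ref{l2}. We have not done this, and we leave it as a conjecture.

\begin{conjecture}
There exists $\Lambda=\Lambda(n)$ such that the K\"ahler-Einstein current of every $n$-dimensional projective variety $X$ with klt singularities and ample canonical divisor satisfies $\int_{X_{reg}}|\Rm|^2\leq\Lambda\Vol(X)$.
\end{conjecture}

Our method gives no rate for the volume of the thin part. The collar lemma for hyperbolic surfaces suggests that the true rate is polynomial.

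\begin{conjecture}
In Theorem \ref{main1}(1), one can take $\kappa=C^{-1}\delta^C$ with $C=C(n)$.
\end{conjecture}

\end{document}
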